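\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\setlist[enumerate]{label=(\textit{\roman*}),itemsep=1pt}
\setlist[itemize]{itemsep=1pt}

\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bL}{\boldsymbol L}
\newcommand{\bl}{\boldsymbol l}
\newcommand{\BS}{\mathsf S^{\Sigma}_{\bL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\tod}{\xrightarrow[n\to\infty]{(d)}}

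\title{Universality of compact Brownian surfaces,\\ orientable or not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a uniform random bipartite map with prescribed face degrees on any compact surface, orientable or not, with or without a boundary. Assume that no internal face is macroscopic and that the boundary lengths are at most of the critical order. We show that the rescaled map converges in distribution for the Gromov--Hausdorff--Prokhorov topology. The limit depends only on the topology and on the limiting boundary lengths. It is a topological surface of the expected type and has Hausdorff dimension~$4$.

This was known for quadrangulations of orientable surfaces, by a theorem of Bettinelli and Miermont, and for general degrees on the sphere and the disk, by a theorem of Marzouk. The proof uses a randomized version of the Bouttier--Di~Francesco--Guitter bijection that works on every surface, and a local comparison with planar maps.
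\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

\paragraph{Scaling limits on orientable surfaces.}
Le~Gall~\cite{LG13} and Miermont~\cite{Mie13} proved that a uniform quadrangulation of the sphere with $n$ faces, with distances divided by $n^{1/4}$, converges to the Brownian sphere. On the other orientable surfaces, Bettinelli~\cite{Bet16} obtained subsequential limits and found their topology. Bettinelli and Miermont then proved that the limit is unique, first for the disk~\cite{BM17} and then for every compact orientable surface \cite[Theorem~1.1]{BM22}. In \cite[Section~1.6]{BM22}, they ask for two extensions of their theorem: to nonorientable surfaces, and to other models of maps. We obtain both, for bipartite maps with general face degrees.

\paragraph{Universality.}
Many models are known to converge to the Brownian sphere; see for instance \cite{LG13,Abr16,AA21} and, for a recent account, \cite{Stu26}. Marzouk~\cite{Mar22} showed that bipartite planar maps with prescribed face degrees converge to the Brownian sphere or disk if and only if no internal face is macroscopic. In positive genus, we know of no proof of convergence for a model other than quadrangulations. Subsequential limits are known for essentially simple triangulations of the torus~\cite{BHL19}.

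\paragraph{Nonorientable surfaces.}
Chapuy and Do{\l}\k{e}ga~\cite{CD17} extended the encoding of~\cite{CMS09} to bipartite quadrangulations of closed nonorientable surfaces. They deduced the convergence of the radius and of the distance profile. To our knowledge, convergence of the metric space was not known on any nonorientable surface. Bettinelli~\cite{Bet22} extended the encoding to all face degrees. Beyond triangulations and quadrangulations, however, the labels of his encoding objects obey global constraints, which make them hard to count. This difficulty already arises for quadrangulations with a boundary, because a boundary is a face of large degree.

\subsection{Generalities and terminology on maps}

Throughout, $\Sigma$ is a closed connected surface, orientable or not, and $g=2-\chi(\Sigma)$ is its Euler genus. Maps on~$\Sigma$ are considered up to homeomorphism and are rooted at an oriented corner. A map has $\kappa\ge0$ distinct numbered \emph{holes}. A hole is either a face of degree~$2l$, or a vertex, in which case we set $l=0$. We call $l$ its \emph{half-perimeter}. The other faces are \emph{internal}.

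As in~\cite{BM22}, a map~$M$ is seen as a marked measured metric space. We write $d$ for the graph distance on the vertex set $V(M)$ and $\mu$ for the counting measure. The mark $\partial^i$ is the set of vertices of the $i$-th hole, and $\nu^i$ is the image on $\partial^i$ of the counting measure on the corners of that hole. The \emph{Gromov--Hausdorff--Prokhorov} (GHP) distance between two such spaces is an infimum over isometric embeddings into a common space. The quantity minimized is the largest of the Hausdorff distances between the spaces and between corresponding marks, and of the Prokhorov distances between corresponding measures.

We write $\|x\|$ for the sum of the coordinates of a tuple. The \emph{oscillation} of an object carrying heights is its largest height minus its smallest one. The letters $c$, $C$ denote positive constants that do not depend on~$n$.

\subsection{The main convergence result}

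For each $n$, let $(k_f)_{f\in F_n}$ be a finite family of positive integers and let $\bl_n=(l_n^1,\dots,l_n^\kappa)$ be a tuple of nonnegative integers. Set
\[
\sigma_n^2=\sum_{f\in F_n}k_f(k_f-1),\qquad N_n=\sum_{f\in F_n}(k_f-1),\qquad \Delta_n=\max_{f\in F_n}k_f,\qquad a_n=\sqrt{2\sigma_n/3}.
\]
Let $M_n$ be uniform among the rooted bipartite maps on~$\Sigma$ whose internal faces have degrees $(2k_f)_{f\in F_n}$ and whose holes have half-perimeters~$\bl_n$. For each $\bL\in[0,\infty)^\kappa$, we construct in Section~\ref{seccont} a random space~$\BS$, the \emph{Brownian surface} of type $(\Sigma,\bL)$.

\begin{thm}\label{main}
Assume that $\Delta_n/\sigma_n\to0$ and that $\bl_n/\sigma_n\to\bL\in[0,\infty)^\kappa$. Then $M_n$ is well defined for large~$n$ and, for the GHP topology,
\[
\Big(V(M_n),\ \frac{d}{a_n},\ (\partial^i)_{i\le\kappa},\ \frac{\mu}{N_n},\ \Big(\frac{\nu^i}{2\sigma_n}\Big)_{i\le\kappa}\Big)\tod\BS .
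\]
\end{thm}

For quadrangulations with $n$ internal faces, $\sigma_n^2=2n$, $N_n=n$ and $a_n=(8n/9)^{1/4}$. If $\Sigma$ is also orientable, we recover \cite[Theorem~1.1]{BM22}, so that $\BS$ is the space defined there. The theorem applies to $2q$-angulations for every $q\ge2$, and $q$ may depend on~$n$.

\paragraph{Topology and Hausdorff dimension.}
Let $b$ be the number of positive coordinates of~$\bL$.

\begin{prp}\label{topo}
Almost surely, $\BS$ is homeomorphic to $\Sigma$ minus $b$ open disks with disjoint closures, and its boundary components are the marks with $L^i>0$. It is locally of Hausdorff dimension~$4$, and its boundary is locally of Hausdorff dimension~$2$.
\end{prp}

It follows that the assumption $\Delta_n=o(\sigma_n)$ cannot be relaxed to $\Delta_n=O(\sigma_n)$ on any surface. Indeed, one more internal face with half-degree of order $\sigma_n$ acts as a hole, and adds a boundary component to the limit.

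\paragraph{Random degrees.}
The theorem can be applied conditionally on the degrees. As an example, we extend to all closed surfaces the result of Abraham~\cite{Abr16} for the sphere.

\begin{crl}\label{unif}
A uniform rooted bipartite map on $\Sigma$ with $n$ edges, endowed with the distance $(2n)^{-1/4}d$ and the uniform probability on its vertices, converges in distribution to $\mathsf S^\Sigma_\varnothing$ for the GHP topology.
\end{crl}

\paragraph{Method of proof.}
As in \cite{CD17,Bet22}, our encoding requires an orientation of certain level loops. We orient them by independent coin flips, and then we forget the cyclic order of the edges around each black vertex of the resulting mobile. What remains, the \emph{skeleton}, is exactly uniform in a set defined by local constraints.

We then compute the limiting law of the subgraph spanned by finitely many random vertices, following the scheme decomposition of \cite{CMS09,Bet16}. At its branch points, the forgotten orders are asymptotically independent and uniform. This use of symmetry is inspired by Addario-Berry and Albenque~\cite{AA21}. It gives the convergence of the height process.

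It remains to identify the limiting metric. In the planar case, this follows from an inequality and an equality in law, as in~\cite{LG13}. In general, we compare the map locally with planar pieces, as in~\cite{BM22}, but we do not find the limits of the pieces. Instead we transfer a discrete property: any two vertices are joined by a nearly shortest path made of boundedly many paths of a tree of geodesics.

\subsection{Perspectives}

We do not treat nonbipartite maps, such as triangulations, or maps with an unbounded number of macroscopic faces. Beyond general facts, our proof uses two planar inputs from~\cite{Mar22}, recalled in Sections~\ref{secforest} and~\ref{secplanar}. Their analogs would be needed for any such extension.

\subsection{Organization of the paper}

Section~\ref{secbij} presents the encoding and Section~\ref{seccont} constructs~$\BS$. Section~\ref{secenc} gives the scaling limit of the encoding objects, with one computation postponed to Appendix~\ref{appcore}. The results above are proved in Section~\ref{secproof}.

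We usually drop the index~$n$. Note that $\sigma\to\infty$ and $\sigma^2/\Delta\le N\le\sigma^2$, so that $N/\sigma\to\infty$. The number of vertices of $M_n$ is deterministic, so a hole that is a vertex is just a uniform vertex. By \cite[Lemma~3.1]{BM22} and Lemma~\ref{bismut} below, we may thus assume that \emph{all holes are faces}. A hole is \emph{large} if $L^i>0$, and \emph{small} otherwise.

\section{A variant of the Bouttier--Di Francesco--Guitter bijection}\label{secbij}

\subsection{Basic construction}

We represent each face, internal or not, by a polygon with a distinguished oriented side. Glue these polygons uniformly at random, conditionally on obtaining a bipartite map on~$\Sigma$. Up to the root, the result has the law of~$M_n$, since both laws weight a map by the inverse of its number of automorphisms. Choosing a uniform vertex~$v_*$, we get a uniform \emph{pointed gluing}.

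A \emph{profile} gives an integer \emph{height} to each corner of each polygon, in such a way that heights vary by $\pm1$ along each side. Profiles that differ by a global constant are identified. A side whose ends have heights $i-1$ and $i$ has \emph{level}~$i$. A \emph{matching} is an involution of the set of sides that has no fixed point and preserves levels.

A matching $\alpha$ defines a gluing, in which $x$ is glued to $\alpha x$, upper end to upper end. The vertices inherit heights, and those that are not local minima are called \emph{white}. Taking the distances to~$v_*$ as heights, we see that the pointed gluings are exactly the pairs (profile,~$\alpha$) that yield the surface~$\Sigma$ and a single local minimum.

Fix a profile and any matching~$\alpha$. We define two more matchings.
\begin{itemize}
\item A \emph{slot} of level $i$ is an arc of the boundary of a polygon that starts and ends with a side of level~$i$, and whose inner corners have height at least~$i$. Each side is an end of exactly one slot, so a $2k$-gon has $k$ slots. The matching $\beta$ exchanges the two end sides of each slot. It depends only on the profile.
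\item The descending edges at a white vertex cut its neighborhood into \emph{sectors}. The matching $\gamma$ exchanges the two sides that bound each sector. At level~$i$, it depends only on the profile and on the restriction of $\alpha$ to level $i+1$.
\end{itemize}
The orbits of $\langle\beta,\gamma\rangle$ are the \emph{level loops}. They are even cycles in which $\beta$-pairs and $\gamma$-pairs alternate. A \emph{selection} is a set $Y$ of sides that contains exactly one side of each $\beta$-pair and one side of each $\gamma$-pair. There are two choices on each level loop.

Given $Y$, define a permutation $\psi$ of the sides by $\psi(x)=x$ and $\psi(\gamma x)=\beta x$ for $x\in Y$. It preserves levels and satisfies $\psi\gamma=\beta\psi$. We set
\[
\tau=\psi\,\alpha\,\psi^{-1},
\]
and call the pair (profile,~$\tau$) the \emph{skeleton}.

Conversely, start from a profile and any matching~$\tau$, and proceed from the top level down. Once $\alpha$ is known at level $i+1$, we know $\gamma$ and the level loops at level~$i$. We choose $Y$ on each of these loops with a fair coin, and set $\alpha=\psi^{-1}\tau\psi$ at level~$i$. We call the outcome the \emph{random selection} of the skeleton. This procedure produces every pair $(\alpha,Y)$ that leads to~$\tau$, and only those. We have proved the following.

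\begin{prp}\label{bij}
Fix a profile, and give each pair $(\alpha,Y)$ the weight $2^{-\#\{\text{level loops}\}}$. The pairs with a given $\alpha$ have total weight~$1$. So do the pairs with a given~$\tau$, and their weights form the law of the random selection. Under this law, the choices made at slots of pairwise distinct levels are independent and fair.
\end{prp}

\subsection{The mobile and the geodesic tree}

Put a black vertex in each polygon. For each slot, join this vertex to the corner at the upper end of the selected side of the slot. The resulting graph is the \emph{mobile}. If the surface is oriented and $Y$ is the set of descending sides, it is the mobile of~\cite{BDG04}.

Each sector contains exactly one of these corners. Hence mobile edges and descending edges alternate around each white vertex. Name the two borders of the mobile edge of a slot after the two end sides of that slot, in the order in which they appear along the polygon. The border that faces a side $y$ across a sector is then named $\psi(y)$. Therefore $\tau$ pairs the two borders of each white corner of the mobile, and the white vertices are the orbits of $\langle\beta,\tau\rangle$.

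Thus \emph{the skeleton determines the mobile as a graph, its heights, and the way its edges are arranged and twisted around the white vertices. The selection only affects the cyclic order of the edges around the black vertices.}

\begin{lmm}\label{faces}
The mobile is cellularly embedded in the surface defined by~$\alpha$, with one face for each local minimum.
\end{lmm}

\begin{proof}
Split each white vertex of the map along the mobile edges, into one vertex for each white corner. In the resulting graph~$\cG$, every vertex other than a local minimum has exactly one descending edge. So $\cG$ is a forest with one tree for each local minimum. The mobile cuts each polygon into disks, each of which is a collar of a path of consecutive sides. The surface cut along the mobile is thus a thickening of~$\cG$.
\end{proof}

Suppose now that there is a single local minimum~$v_*$. Then $\cG$ is a plane tree, the \emph{geodesic tree}, and it contains all the edges of the map. Its \emph{contour} follows the sides of the polygons, and passes once through each white corner of the mobile. The map is recovered from~$\cG$ by identifying the corners of each white vertex.

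For vertices $u$, $v$ of the map, we let $d^{(m)}(u,v)$ be the minimal length of an \emph{$m$-path} from $u$ to~$v$, that is, of a concatenation of the images of at most $m$ paths of~$\cG$. Clearly $d\le d^{(m+1)}\le d^{(m)}$.

\subsection{Locality}

We refine the mobile into a graph~$\cU$ by replacing each black vertex with the \emph{tree of its polygon}. The vertices of this tree are the slots and a root. The parent of a slot is the smallest slot that strictly contains it, or the root if there is none. The height of a slot is its level, and the height of the root is the minimal height of the polygon. Each slot remains joined to its white vertex, which has the same height. Around the slot, this edge lies next to the edge to the parent, on one side or the other according to~$Y$. The contour of~$\cG$ runs parallel to the boundary walk of~$\cU$, at the same heights.

A \emph{chart} is a triple $(A,e_0,r)$ with $r\in\Z\cup\{-\infty\}$ such that:
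\begin{itemize}
\item $A$ is a set of vertices of $\cU$ of height greater than~$r$, and it induces a forest;
\item $e_0$ is the only edge from $A$ to a vertex outside~$A$ of height greater than~$r$.
\end{itemize}
The contour passes twice along~$e_0$. The \emph{seams} of the chart are the two paths of~$\cG$ that go from these passages down to~$v_*$. Two skeletons have a \emph{common} chart if it is a chart of both, with the same polygons, the same heights, and the same pairing $\tau$ at the white vertices of~$A$.

\begin{lmm}\label{local}
Let $U$ and $T$ be skeletons with a common chart $(A,e_0,r)$. Their random selections can be coupled so as to agree on the slots of~$A$. Assume that they do agree, that both maps have a single local minimum, and that $d_T^{(m)}\le d_T+\eta$. Let $\eps\ge\eta$. Then every white vertex $u\in A$ of height greater than $r+2\eps+1$ satisfies one of the following:
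\begin{enumerate}[label=(\textit{\alph*})]
\item $d_U^{(m+1)}(u,v)\le2\eps+1$ for some vertex $v$ of a seam;
\item $d_U^{(m)}(u,v)\le d_U(u,v)+\eta$ for every vertex $v$ with $d_U(u,v)\le\eps$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\cU_i$ be the subgraph of $\cU$ induced by the vertices of height at least~$i$, except the white vertices of height~$i$. In~$\cU_i$, each slot of level~$i$ has lost two adjacent edges; call their place a \emph{gate}. When we turn in a sector at height~$i$, crossing an ascending edge from $y$ to $\alpha y$ amounts to following the contour around the subtree of~$\cG$ above this edge. Hence $\gamma$ links consecutive gates along the boundary walks of~$\cU_i$. The level loops at level~$i$ are thus the boundary walks of $\cU_i$ that meet a gate, and choosing $Y$ on a loop amounts to choosing its direction.

For $i>r$, each component of $\cU_i\cap A$ is a tree, which can be joined to the rest of $\cU_i$ only by~$e_0$. Its boundary is therefore a whole boundary walk or, for at most one component, a single arc of one. So the random selection on~$A$ is obtained by orienting these ribbon trees independently and selecting the descending sides. Its law depends only on the chart, which gives the coupling.

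A vertex of $\cG$ at height~$i$ corresponds to a \emph{run} of height~$i$, that is, a maximal contour interval with heights at least~$i$. If $i>r$, a run that meets $A$ either stays in~$A$ or passes along~$e_0$. In the second case, the vertex lies on a seam. Call a white vertex of $A$ of height $i>r+1$ \emph{inner} if none of the runs of height $i-1$ that contain its corners passes along~$e_0$. This notion is the same in $U$ and in~$T$. The neighbors of an inner vertex lie in~$A$, and its edges, together with their distribution among its corners, are the same in both maps. A white vertex of $A$ of height greater than $r+1$ that is not inner is adjacent to a seam.

Let $d_U(u,v)\le\eps$. Follow a shortest path of~$U$ from $u$ to~$v$, and stop at its first vertex that is not inner, or at~$v$ if there is none. Call the endpoint~$v'$. This is also a path of~$T$. So there is an $m$-path of~$T$ from $u$ to~$v'$ of length at most $d_U(u,v')+\eta\le2\eps$, and its heights exceed $r+1$. If it meets a vertex that is not inner, then its part up to the first such vertex is an $m$-path of~$U$, and (\textit a) holds. Otherwise $v'=v$ and the whole path is an $m$-path of~$U$.
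\end{proof}

\section{Construction from a continuous unicellular map}\label{seccont}

The following construction extends that of \cite[Section~6]{BM22}. Fix an integer $p\ge2$. A \emph{scheme} is a map on $\Sigma$ with one internal face and one external face for each large hole. The external faces have simple and disjoint boundaries. There is one leaf for each small hole, there are $p$ further numbered leaves called \emph{marks}, and all other vertices have degree~$3$. The scheme is rooted by orienting the corner of the first mark. There are finitely many schemes, and at least one. An edge is a \emph{boundary edge} if it is incident to an external face, and \emph{internal} otherwise.

Give the edges lengths $\ell_e>0$, in such a way that the $i$-th external face has perimeter~$L^i$. Give the vertices real heights, equal to $0$ at the first mark, and let $z_e$ be the height increment along~$e$. The contour of the internal face has length
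\[
w=\|\bL\|+2\sum_{e\text{ internal}}\ell_e .
\]
Let $\varphi_t$ be the centered Gaussian density with variance~$t$, and set $q(w)=w\varphi_1(w)$. We choose the scheme, the lengths and the heights with a density proportional to
\begin{equation}\label{param}
q(w)\prod_{e\text{ internal}}\varphi_{\ell_e}(z_e)\prod_{e\text{ boundary}}\varphi_{3\ell_e}(z_e)
\end{equation}
with respect to the counting and Lebesgue measures. This is integrable, as one sees by bounding $\varphi_t$ by $t^{-1/2}$ outside a spanning tree. We interpolate the heights by independent Brownian bridges, with variance~$1$ per unit length on internal edges and $3$ on boundary edges. This gives a function~$\zeta$ on the metric graph. We denote by $\Theta_p$ the scheme with its lengths and~$\zeta$.

Let $\mathsf c(x)$, $0\le x\le w$, be the contour of the internal face, started at the root. Let $X$ be a Brownian first-passage bridge from $0$ to $-w$ of duration~$1$, and let $\underline X$ be its running minimum. It codes a Brownian forest of width~$w$ and unit area, which we graft along~$\mathsf c$. Let $Z$ be the head of the Brownian snake driven by $X-\underline X$. On the circle $\bT=\mathbb R/\Z$, set
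\[
W_t=Z_t+\zeta\big(\mathsf c(-\underline X_t)\big).
\]
Write $s\sim t$ if $s$ and $t$ code the same point of the scheme with its grafted trees. This is a closed equivalence relation. Finally, set
\begin{gather*}
d_W(s,t)=W_s+W_t-2\max\Big(\min_{[s,t]}W,\ \min_{[t,s]}W\Big),\\
D^*(s,t)=\inf\Big\{\sum_{j=1}^md_W(s_j,t_j)\ :\ m\ge1,\ s_1=s,\ t_m=t,\ t_j\sim s_{j+1}\text{ for }j<m\Big\},
\end{gather*}
where $[s,t]$ and $[t,s]$ are the two arcs between $s$ and~$t$.

Let $B^i\subset\bT$ be the closed set of times that code a point of the $i$-th hole, be it a boundary cycle or a leaf. Let $\lambda^i$ be the length measure of this hole, carried to $B^i$ by the hitting times of~$X$. The space $\BS$ is $\bT/\{D^*=0\}$, endowed with~$D^*$ and with the images of the sets~$B^i$, of the Lebesgue measure and of the measures~$\lambda^i$.

\begin{lmm}\label{bismut}
Add a new mark at the point coded by an independent uniform time. The result is distributed as the same construction with $p+1$ marks. In particular, the law of $\BS$ does not depend on~$p$, and a small hole is a point sampled from the area measure. If $\Sigma$ is the sphere, then $\mathsf S^\Sigma_\varnothing$ is the Brownian sphere and, for $L>0$, $\mathsf S^\Sigma_{(L)}$ is the Brownian disk of perimeter~$L$.
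\end{lmm}

\begin{proof}
We use Bismut's decomposition of the It\^o measure \cite[Chapter~XII]{RY99}, disintegrated with respect to the area. In a Brownian forest of width $w$ and unit area, a uniform point lies at height $h$ above the floor point~$x$ with density $2q(w+2h)/q(w)$. Given $(x,h)$, the trees grafted on the floor and on both sides of the branch to this point form a Brownian forest of width $w+2h$ and unit area. The snake is a Brownian motion along the branch. Every scheme with $p+1$ marks is obtained in a unique way by grafting a leaf on a scheme with $p$ marks. Hence \eqref{param} for $p$ marks becomes \eqref{param} for $p+1$ marks.

The Brownian disk is defined by the same formulas, from a forest of width~$L$ grafted on a circle~\cite{BM17}. Adding two marks to it and orienting it at random gives~$\Theta_2$. For the Brownian sphere, the root and a uniform point of the Brownian tree are joined by a branch whose length~$h$ has a density proportional to $q(2h)$. This gives $\Theta_2$ again.
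\end{proof}

\section{Scaling limit of the encoding objects}\label{secenc}

\subsection{The core}

We define a probability $\bQ$ as follows. Take a uniform skeleton among those whose mobile is connected with cycle rank~$g$. Draw its random selection, and mark $p\ge2$ distinct uniform white vertices. Let $\cE$ be the event that the mobile is a one-face map on~$\Sigma$, and set $\bP=\bQ(\,\cdot\mid\cE)$. By Proposition~\ref{bij} and Lemma~\ref{faces}, the gluing $\alpha$ under $\bP$ is a uniform pointed gluing. It has $N+\|\bl\|-\kappa+1-g\sim N$ white vertices.

We also need a version without height constraints. In a \emph{free skeleton}, the heights of each polygon are given up to a constant of their own, and $\tau$ is any pairing of the sides. Its mobile is defined as a graph in the same way. It \emph{closes} if the constants can be chosen so that $\tau$ preserves levels. Let $\bQ^0$ be the uniform law on marked free skeletons with a connected mobile of cycle rank~$g$. Number the slots of each polygon. Under~$\bQ^0$, the profiles of the polygons are then independent and uniform, and they are independent of the way the slots are attached. Conditioning $\bQ^0$ on closing gives the law of the skeleton under~$\bQ$.

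The \emph{core} is obtained from the mobile by repeatedly deleting the leaves that are neither marks nor holes. Its \emph{nodes} are the marks, the holes, and the vertices of degree at least~$3$. They are linked by paths called \emph{chains}. The \emph{size} $R_e$ of a chain~$e$ is the sum of $k_f$ over the polygons strictly inside it. The core is \emph{dominant} if the marks and small holes have degree~$1$, and the remaining nodes other than large holes have degree~$3$.

On~$\cE$, a dominant core yields a scheme: replace each large hole with the boundary of its polygon, and orient the root with a fair coin. We give length $k_f/2\sigma$ to each polygon of a chain, and length $1/2\sigma$ to each side of a large hole. We interpolate the heights linearly, and divide them by~$a_n$. Let $\Theta_{n,p}$ be the result. The next statement is proved in Appendix~\ref{appcore}.

\begin{prp}\label{core}
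Fix $p\ge2$.
\begin{enumerate}
\item Under $\bP$, the core is dominant with probability tending to~$1$, and $\Theta_{n,p}$ converges in distribution to~$\Theta_p$. The largest oscillation of a core polygon other than a large hole is $o(a_n)$ in probability.
\item For large $n$, we have $\bQ(\cE)\ge c$ and $\bQ^0(\text{closes})\ge c\,\sigma^{-g/2}$.
\item The number of pointed gluings on~$\Sigma$, divided by the number of pointed gluings of the same polygons on the sphere, is of order $(N\sqrt\sigma)^g$.
\end{enumerate}
\end{prp}

\subsection{The hanging forest}\label{secforest}

Let $\varrho$ be the total number of slots of the polygons of the core, holes included. The rest of the mobile hangs at $\varrho$ places. There is one for each white corner of the core, and one for each of these slots whose edge is not in the core. By Proposition~\ref{core}, under~$\bP$, the ratio $\varrho/\sigma$ is bounded away from $0$ and $\infty$ in probability.

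At each place hangs a sequence of polygons, with their descendants. We encode it by a plane tree, as Janson and Stef\'ansson do~\cite{JS15}. The empty sequence is a leaf. A sequence that starts with a $2k$-gon is a vertex with $k$ children. These encode the sequences hanging at its $k-1$ other slots, and then the remainder of the sequence. Here slots are ordered by their descending sides, for the orientation transported from the core. Each vertex is labeled with the height of the white vertex at which its sequence hangs.

A hanging $2k$-gon can be attached in $2k$ ways, by choosing a slot and an orientation. Hence, under~$\bQ$ and given the core with its heights, we obtain a uniform forest with $\varrho$ trees and with outdegrees $k_f$, for $f$ outside the core. The labels of the children of a vertex, relative to their parent, form an independent uniform bridge with steps at least~$-1$. The heights in a polygon lie within $1$ of the range of the levels of its slots, so the labels control all the heights.

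\begin{lmm}\label{forest}
The following holds under~$\bP$, for every $\eta>0$.
\begin{enumerate}
\item Choose at most $\theta\sigma$ trees as a function of the core and its heights. The probability that one of them has oscillation greater than $\eta a_n$ tends to $0$ as $n\to\infty$ and then $\theta\to0$.
\item Choose at least $\eta\sigma$ trees in the same way. The sum of $k_f(k_f-1)/\sigma^2$ over their polygons is bounded away from $0$ in probability.
\item The probability that some tree has oscillation greater than $\eta a_n$ tends to $0$ as $n\to\infty$ and then $p\to\infty$.
\end{enumerate}
\end{lmm}

\begin{proof}
Since $\bQ(\cE)\ge c$, we may argue under~$\bQ$, given a core with $\varrho$ of order~$\sigma$. The polygons of the core contribute at most $\Delta\varrho=o(\sigma^2)$ to~$\sigma^2$. We erase the vertices with one child, which keeps the forest uniform and does not change the other labels. We rescale the depth-first order to $[0,1]$ and use two facts.

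The first is the following result of Marzouk \cite[Theorem~6]{Mar22}. Consider a uniform labeled forest with $\varrho$ trees and prescribed outdegrees, none equal to~$1$, whose root labels also form a uniform bridge. Then its label process in depth-first order, divided by $(\sigma+\varrho)^{1/2}$, is tight in $C([0,1])$. Consequently, with high probability, the labels have small oscillation on every short interval contained in one of our trees.

The second is that the sequence of outdegrees is a cyclic shift of a uniformly random arrangement. The {\L}ukasiewicz path divided by $\sigma$ is therefore tight, with continuous limits \cite[Theorem~24.1]{Bil68}. Moreover, by the variance bound for sampling without replacement, the proportion of the leaves and the proportion of $\sum k_f(k_f-1)$ that lie in an interval are uniformly close to its length.

By the first fact, the number of trees with oscillation greater than $\eta a_n$ is tight. The trees are exchangeable, so (\textit i) follows. For (\textit{ii}), we may assume that the first trees are chosen. They end after the {\L}ukasiewicz path has reached $-\eta\sigma$, so the second fact applies.

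For (\textit{iii}), use the forest hanging from the core with two marks. A polygon outside the core with $p$ marks, together with its descendants, occupies a depth-first interval of this forest that contains no mark. The $p-2$ other marks are uniform white vertices. For large~$p$, all such intervals thus contain a small proportion of the leaves. They are short by the second fact, and have small oscillation by the first.
\end{proof}

\subsection{Convergence of the encoding processes}

We parametrize the contour of~$\cG$ by~$\bT$, with a uniform origin and a uniform direction. We do so in such a way that it spends time $1/\#V(M_n)$ in the corners of each white vertex, and the remaining time $1/\#V(M_n)$ on the sides. Let $W_n(t)$ be the height at time~$t$, relative to time~$0$ and divided by~$a_n$. Write $s\sim_nt$ if $s$ and $t$ are spent in corners of the same white vertex. Choose a time of visit for each corner of the $i$-th hole. Let $B_n^i$ be the set of these times, and let $\lambda_n^i$ give mass $1/2\sigma$ to each of them. We view $\sim_n$ as a closed subset of~$\bT^2$.

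\begin{prp}\label{contour}
Under $\bP$, for the uniform, Hausdorff and Prokhorov distances,
\[
\big(W_n,\sim_n,(B_n^i),(\lambda_n^i)\big)\tod\big(W,\sim,(B^i),(\lambda^i)\big).
\]
\end{prp}

\begin{proof}
Take the origin and $p-1$ independent uniform times. With probability tending to~$1$, they fall in corners of $p$ distinct white vertices, which we use as marks. They cut $\bT$ into $p$ arcs, along which the contour follows $p$ paths of the scheme. Let $I_j=[(j-1)/p,j/p]$. From $\Theta_{n,p}$, we build the following approximations.
\begin{itemize}
\item For $W_n$, the linear interpolation of the heights of the successive marks at the times $j/p$.
\item For $\sim_n$, the union of the sets $I_j\times I_{j'}$ such that $j=j'$, or such that the paths $j$ and $j'$ follow the two sides of a common internal edge.
\item For $B_n^i$, the union of the $I_j$ whose path meets the $i$-th hole. For $\lambda^i_n$, the measure that spreads uniformly on $I_j$ the length of this hole covered by the path~$j$.
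\end{itemize}
They are continuous functions of $\Theta_{n,p}$, so they converge to the same functions of~$\Theta_p$. By the approximation theorem \cite[Theorem~4.2]{Bil68}, it suffices to show that the errors vanish in probability as $p\to\infty$, both in the continuum and in the limit superior over~$n$.

The ordered times are uniformly close to the points $j/p$; in the continuum, this follows from Lemma~\ref{bismut}. This settles the case of the boundaries. It also settles that of the relation. Indeed, two distinct arcs contain identified times if and only if their paths share an internal edge, because any two corners at a vertex of degree~$3$ lie on the two sides of one edge.

In the continuum, the error on $W$ vanishes by continuity, and so does the largest oscillation of $\zeta$ along one of the $p$ paths. The oscillation of $W_n$ on an arc exceeds the oscillation of $\Theta_{n,p}$ along its path by at most twice the sum of two rescaled quantities. These are the largest oscillation of a core polygon other than a large hole, and the largest oscillation of a hanging tree. We conclude by Proposition~\ref{core} and Lemma~\ref{forest}(\textit{iii}).
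\end{proof}

\section[Proof of the main results]{Proof of Theorem~\ref{main}}\label{secproof}

\subsection{A criterion, and the planar case}\label{secplanar}

Let $v_n(t)$ be the last vertex visited at time~$t$, and set $D_n(s,t)=d(v_n(s),v_n(t))/a_n$. The distance in~$\cG$ gives $D_n\le d_{W_n}+2/a_n$. By the triangle inequality, $D_n$ is thus tight for the uniform distance, with continuous limits. Along a subsequence, the convergence of Proposition~\ref{contour} holds jointly with that of $D_n$ to a pseudometric~$D$. We assume it to be almost sure, by Skorokhod's theorem. We have $D\le d_W$, and $D$ vanishes on $\sim$ because $\sim_n$ converges to~$\sim$. Hence
\[
D\le D^* .
\]
The correspondence $\{(v_n(t),t):t\in\bT\}$ has vanishing distortion. After a slight enlargement, it is compatible with the marks and nearly carries couplings of the measures. By \cite[Lemma~3.3]{BM22}, the rescaled map converges for the GHP topology to $\bT/\{D=0\}$. So Theorem~\ref{main} will follow if $D=D^*$ for every subsequential limit.

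\begin{lmm}\label{criterion}
All subsequential limits satisfy $D=D^*$ almost surely if and only if
\begin{equation}\label{P}
\lim_{m\to\infty}\ \limsup_{n\to\infty}\ \bP\Big(\max_{u,v}\big(d^{(m)}(u,v)-d(u,v)\big)>\eta\,a_n\Big)=0\qquad\text{for all }\eta>0 .
\end{equation}
\end{lmm}

\begin{proof}
An $m$-path is described by times $s_1,t_1,\dots,s_m,t_m$ with $t_j\sim_ns_{j+1}$. If $d^{(m)}\le d+\eta a_n$ for infinitely many~$n$, we may pass to the limit in these times, and we get $D^*\le D+\eta$. So \eqref{P} implies $D=D^*$.

Conversely, assume that $D=D^*$ along a subsequence. Consider a finite net of~$\bT$. We see that there is a random finite $m$ such that the infimum defining $D^*$ is reached within $\eta/2$ in $m$ steps, for all pairs of times. Approximating pairs in $\sim$ by pairs in~$\sim_n$, we get $d^{(m)}\le d+\eta a_n$ for large~$n$. Thus every subsequence has a further subsequence along which \eqref{P} holds. As $d^{(m)}$ decreases with~$m$, this implies~\eqref{P}.
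\end{proof}

\begin{lmm}\label{planar}
Property \eqref{P} holds when $\Sigma$ is the sphere and there is either no hole or one large hole.
\end{lmm}

\begin{proof}
By \cite[Theorem~2]{Mar22}, in these two cases and under our assumptions, the map with the distance $d/a_n$ and the uniform probability converges for the GHP topology to the Brownian sphere or to the Brownian disk of perimeter~$L^1$. By Lemma~\ref{bismut}, the values of $D$ and $D^*$ at two independent uniform times have the same law. Since $D\le D^*$ and both are continuous, they are equal.
\end{proof}

\subsection{Planar pieces}

Assume that the core is dominant. The first and last white vertices of a chain are its \emph{end vertices}. At each end vertex, choose a direction of rotation with a fair coin. Split the vertex into one vertex for each of its core edges, and let each edge keep the next corner of the core, with the tree hanging there. This cuts the mobile into trees. Those that contain a chain or a large hole are the \emph{pieces}.

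A piece $T$ is itself a skeleton, of cycle rank~$0$, so its random selection defines a planar map. Let $\Psi_{m,\eta}(T)$ be the probability, given~$T$, that this map violates $d_T^{(m)}\le d_T+\eta a_n$.

Let $\cH_\theta$ be the event that the core is dominant, that no chain joins a node to itself, that every chain has size at least $\theta\sigma$, and that the internal polygons of every piece satisfy $\sum k_f(k_f-1)\ge\theta\sigma^2$. As $p\to\infty$, every internal edge of $\Theta_2$ is eventually subdivided by the new marks. Together with Proposition~\ref{core} and Lemma~\ref{forest}(\textit{ii}), this shows that
\begin{equation}\label{good}
\lim_{p\to\infty}\ \lim_{\theta\to0}\ \liminf_{n\to\infty}\ \bP(\cH_\theta)=1 .
\end{equation}

\begin{lmm}\label{pieces}
For all $p$, $\theta$ and $\eta$, the expectation of $\mathbf 1_{\cH_\theta}\sum_T\Psi_{m,\eta}(T)$ under $\bQ$ tends to $0$ as $n\to\infty$ and then $m\to\infty$.
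\end{lmm}

\begin{proof}
Number and orient the chains at random, and fix one of the boundedly many pieces~$T$. Choose a spanning tree of the graph formed by the nodes and chains, which contains the chain of~$T$ if $T$ comes from a chain. This is possible on~$\cH_\theta$. Under~$\bQ^0$, closing prescribes the height increments of the $g$ other chains. Neither $T$ nor $\cH_\theta$ depends on the profiles in these chains. Integrating over these profiles with~\eqref{conc}, we find a closing probability at most $C(\theta\sigma)^{-g/2}$. By Proposition~\ref{core}(\textit{ii}), it is thus enough to prove the statement under~$\bQ^0$.

Under~$\bQ^0$, condition on the set of polygons of~$T$ and on everything outside~$T$. We may replace $T$ with any skeleton of rank $0$ on the same polygons, provided that we specify where it is attached. For a chain, this means two distinct white vertices with their directions of rotation. For a hole, it means a given number of its slots, again with directions. The number of such choices does not depend on the skeleton. So $T$ is uniform, and its map is a uniform pointed planar map.

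Its faces satisfy the assumptions of Theorem~\ref{main} along subsequences, with a parameter between $\sqrt\theta\,\sigma$ and~$\sigma$. Lemma~\ref{planar} holds along every sequence of such sets of polygons, hence uniformly over them.
\end{proof}

\subsection{Covering by charts}

\begin{lmm}\label{cover}
Fix $p$ and $\eta>0$. There exist $\delta>0$ and $J$ such that the following holds under~$\bP$ with probability at least $1-\eta$, for large~$n$. There are at most $J$ charts and at most $J$ contour intervals, called \emph{zones}, such that:
\begin{enumerate}
\item the charts are functions of the skeleton, and each is common to the skeleton and to one of its pieces;
\item the oscillations of the zones add up to at most $\eta a_n$;
\item every white vertex has a corner in a zone, or lies in a chart $(A,e_0,r)$ at height at least $r+\delta a_n$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $K$ be the subgraph of $\cU$ formed by the paths that follow the chains and, for each black node, by the subtree of its polygon spanned by its core slots. A \emph{bush} is a component of $\cU\setminus K$. It is attached to one vertex of~$K$, which we include when computing its oscillation.

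In a large hole, call \emph{special} the core slots, the branch points of the subtree that they span, and the lowest vertex of this subtree. They cut the subtree into monotone paths. A \emph{segment} is one of these paths, or the path of~$K$ between the two end vertices of a chain. The number of segments is bounded.

\emph{Charts.} Consider a segment, let $r$ be its minimal height, and choose one of its ends. Take the vertices of the segment that lie strictly between this end and the first vertex of height~$r$, together with their bushes. Let $A$ be the set of those whose height is greater than~$r$, and let $e_0$ be the first edge of the segment. If $A$ is not empty, this is a chart.

Next, consider a bush with oscillation greater than $\delta a_n$, attached to an inner vertex of a segment or to a special vertex. It is a chart with $r=-\infty$. These bushes occupy disjoint contour intervals, so their number is tight by Proposition~\ref{contour}. All these charts satisfy~(\textit i).

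\emph{Zones.} A white vertex that is not covered by these charts in the sense of~(\textit{iii}) belongs to, or hangs from, one of the following portions of the core.
\begin{enumerate}[label=(\arabic*)]
\item In a chain, the portion between the first and last passages of its segment at height at most $r+2\delta a_n$, including the polygons where these passages occur.
\item An end vertex, or a node other than a large hole.
\item In a large hole, the slots within distance $4\delta a_n$ of a special vertex, in the tree of the polygon.
\end{enumerate}
Indeed, a bush that is not a chart has oscillation at most $\delta a_n$, unless it hangs from a portion of type~(2). If it is attached to an inner vertex of a segment, outside~(1) and at height greater than $r+2\delta a_n$, then it is covered. In a large hole, the remaining bushes are attached within distance $2\delta a_n$ of a special vertex, and their slots in this hole lie within $2\delta a_n$ of the point of attachment.

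Fix $\theta>0$. By Proposition~\ref{core}, if $\delta$ is small, then the following holds with probability close to~$1$ for large~$n$. Each portion of type~(1) has size at most $\theta\sigma$, because a Brownian bridge reaches its minimum only once. Each portion of type~(2) has $o(\sigma)$ slots. For each special vertex, the corners of the slots in~(3) lie in three arcs of at most $\theta\sigma$ sides. This follows by compactness, because the tree coded by a Brownian bridge never identifies more than three times.

We cut these arcs at the points where chains are attached. The zones are the contour intervals that run along all these portions. Their number is bounded independently of $\theta$ and~$\delta$. On a zone, the heights along the core have oscillation $o(a_n)$ as $n\to\infty$ and then $\theta\to0$, by Proposition~\ref{core}. The trees that it visits belong to a family of $O(\theta\sigma)$ trees determined by the core and its heights. Lemma~\ref{forest}(\textit i) now gives~(\textit{ii}) for small~$\theta$.
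\end{proof}

\subsection{Gluing the local estimates}

We now prove~\eqref{P}, which completes the proof of Theorem~\ref{main}. Fix $\eta\in(0,1)$. Using~\eqref{good}, choose $p$ and $\theta$ such that $\bP(\cH_\theta)\ge1-\eta$ for large~$n$. Let $\delta$ and $J$ be given by Lemma~\ref{cover}. Choose $H\ge1$ such that the diameter of $M_n$ is at most $Ha_n$ with probability at least $1-\eta$. Set
\[
\eps=\min(\delta/4,\ \eta/J,\ 1),\qquad \eta'=\eta\eps/H .
\]

For each chart, we couple the random selection of its piece with that of the whole skeleton, as in Lemma~\ref{local}. Under~$\bQ$, each of these selections has the correct law given the skeleton. By Lemma~\ref{pieces} and the bound $\bQ(\cE)\ge c$, we can choose $m$ so that, for large~$n$, all the above events hold and all these planar maps satisfy $d_T^{(m)}\le d_T+\eta'a_n$, with $\bP$-probability at least $1-4\eta$. We work on this event, and apply Lemma~\ref{local} with parameters $\eta'a_n$ and~$\eps a_n$.

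Call \emph{obstacles} the seams of the charts, the zones, and the vertex~$v_*$. A vertex is \emph{attached} to a seam if it satisfies~(\textit a) for this seam. It is attached to a zone if it has a corner in it, and $v_*$ is attached to itself. A vertex attached to no obstacle satisfies~(\textit b).

Take a shortest path between two vertices $u$ and~$v$, and progress along it as follows.
\begin{itemize}
\item If the current vertex is attached to no obstacle, advance by $\lfloor\eps a_n\rfloor$ edges, or to~$v$ if it is closer. By~(\textit b), this part can be replaced with an $m$-path, at an extra cost of at most $\eta'a_n$.
\item Otherwise, choose an obstacle to which it is attached, jump to the last vertex of the path attached to this obstacle, and follow one more edge if $v$ is not reached. For a zone, the jump can be made with a path of~$\cG$, whose length is at most twice the oscillation of the zone. For a seam, go to the seam, follow it, and leave it. Distances along a seam are height differences, so this is a $(2m+3)$-path with an extra cost of at most $4(2\eps a_n+1)$.
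\end{itemize}
Each obstacle is used at most once. For large~$n$, there are at most $3H/\eps$ steps of the first kind. We obtain an $m'$-path from $u$ to~$v$, where $m'$ does not depend on $n$, $u$ or~$v$. Its length exceeds $d(u,v)$ by at most
\[
\frac{3H}{\eps}\,\eta'a_n+2\eta a_n+8J(2\eps a_n+1)\le22\,\eta\,a_n .
\]
Since $\eta$ is arbitrary, \eqref{P} follows.\qed

\subsection{Topology and Hausdorff dimension}

\begin{proof}[Proof of Proposition~\ref{topo}]
We use the composite slices and quadrilaterals of \cite[Sections~4.2 and~5.2]{BM22}. By \cite[Lemma~3.11]{BM22}, each is almost surely a closed disk, locally of Hausdorff dimension~$4$. The boundary of a quadrilateral consists of four geodesic sides. That of a slice consists of two geodesic sides and a base, which is locally of dimension~$2$.

Let $t_1,\dots,t_j$ be the times at which the corners of the internal face of the scheme are visited. They cut $\bT$ into intervals. Endow each interval with the pseudometric $W_s+W_t-2\min_{[s,t]}W$, and condition on the durations of the intervals and on the lengths and vertex heights of the scheme. The quotient by $\sim$ of the interval of a boundary edge is then a slice. The quotient of the two intervals of an internal edge is a quadrilateral. A twist of this edge only reverses the direction in which one interval is read, which does not change the space. Successive quotients commute, so $\BS$ is the metric gluing of these spaces along their geodesic sides. Two points of these sides are glued when they have the same image in the real tree coded by~$d_W$.

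These images form a finite plane tree~$\cT$, spanned by the $t_i$ and a minimum of~$W$. Each $t_i$ is a leaf, because $W$ goes below $W_{t_i}$ immediately on both sides. Draw $\cT$ in a closed disk, with these leaves on the boundary. It cuts the disk into one triangle for each interval. A slice is homeomorphic to its triangle, and a quadrilateral to its two triangles glued along their bases, by homeomorphisms that respect the geodesic sides. The topological gluing is therefore the disk with its boundary arcs paired as in the scheme. This is $\Sigma$ minus the $b$ external faces.

The metric gluing identifies no further points. Indeed, $W$ is $1$-Lipschitz, and distances along an edge of $\cT$ are height differences. Any sequence of steps in the definition of the glued metric can thus be shortened between its first and last visits to such an edge. A bounded number of steps is then enough, and the claim follows by compactness. So the continuous map from the topological gluing onto $\BS$ is a bijection, hence a homeomorphism.

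Finally, the projection from each slice or quadrilateral is $1$-Lipschitz, and it is a local isometry away from the geodesic sides. This gives the dimensions.
\end{proof}

\subsection{Uniform bipartite maps}

\begin{proof}[Proof of Corollary~\ref{unif}]
For a list $\mathbf k$ of half-degrees with sum~$n$, let $\#_\Sigma(\mathbf k)$ and $\#_0(\mathbf k)$ be the numbers of rooted bipartite maps on $\Sigma$ and on the sphere. Up to a factor at most $n+1$, their ratio is that of the numbers of pointed gluings. The cycle rank of a skeleton can be lowered by splitting a white vertex on a cycle, which alters two pairs of~$\tau$. Hence $\#_\Sigma(\mathbf k)\le n^C\#_0(\mathbf k)$ for every~$\mathbf k$.

Say that $\mathbf k$ is \emph{good} if $\Delta\le\log^2n$ and $|\sigma^2/n-9/2|\le n^{-1/4}$. For good lists, Proposition~\ref{core}(\textit{iii}) gives $\#_\Sigma(\mathbf k)\ge n^{-C}\#_0(\mathbf k)$.

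On the sphere, the half-degrees of a uniform rooted and pointed map are the nonzero outdegrees of a Galton--Watson tree conditioned to have $n+1$ vertices~\cite{JS15}. The offspring law is $\frac23\binom{2k-1}{k}(\frac3{16})^k$, $k\ge0$. It has mean~$1$, variance $9/2$ and exponential tails. The conditioning and the pointing only cost polynomial factors. By truncation and Hoeffding's inequality, the probability that the list is not good decays faster than any power of~$n$. The same then holds on~$\Sigma$. For good lists, $a_n\sim(2n)^{1/4}$, and we apply Theorem~\ref{main} conditionally on the degrees.
\end{proof}

\appendix
\section{Scaling limit of the core}\label{appcore}

We prove Proposition~\ref{core}.

\subsection{Preliminaries}

\begin{lmm}\label{polygon}
Give a $2k$-gon a uniform profile, and choose $d\ge2$ distinct slots uniformly. Let $\xi\in\Z^{d-1}$ list their levels relative to the first one.
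\begin{enumerate}
\item If $d=2$, then $\xi$ is symmetric and log-concave, with variance $k/3$.
\item For all $z$, the probability that $\xi=z$ is at most $C_d\,k^{-(d-1)/2}(1+|z|^2/k)^{-d}$.
\end{enumerate}
\end{lmm}

\begin{proof}
Order the slots by their descending sides. Their levels form a random walk with steps of law $P_1(j)=2^{-j-2}$, $j\ge-1$, conditioned to return to~$0$ at time~$k$. Its variance at time $j$ is $2j(k-j)/(k+1)$ \cite{MM07}. The average over $1\le j<k$ is~$k/3$.

Two descending sides with level difference~$j$ cut the polygon into two paths with $\pm1$ steps, of total length $2k-2$ and with displacements $1+j$ and $1-j$. Let $B=(1-4y)^{-1/2}$, and let $\mathsf C$ be the Catalan series. The number of such pairs of paths is $u_{\max(|j|,1)}$, where $u_m=[y^{k-1}]B^2(y\mathsf C^2)^m$. Since $B(1-y\mathsf C^2)=\mathsf C$, we have
\[
u_m-u_{m+1}=[y^{k-1-m}]\,B\,\mathsf C^{2m+1}=\binom{2k-1}{k-1-m}.
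\]
Tail sums of a log-concave sequence are log-concave. So $(u_m)$ is nonincreasing and log-concave, which proves~(\textit i).

Let $P_a$ be the $a$-th convolution power of~$P_1$. We have $P_k(0)\ge ck^{-1/2}$ and, by \cite[Theorem~VII.3.16]{Pet75}, $P_a(j)\le Ca^{-1/2}(1+j^2/a)^{-d}$. Given the gaps $m_1,\dots,m_d$ between the chosen slots, the probability in~(\textit{ii}) is thus at most $C\sqrt k\,(1+|z|^2/k)^{-d}\prod_im_i^{-1/2}$. The gaps form a uniform composition of~$k$, so the last product has expectation at most $Ck^{-d/2}$.
\end{proof}

Under~$\bQ^0$, given the polygons of a chain~$e$, its height increment $\xi_e$ is a sum of independent variables as in~(\textit i). It is therefore log-concave, with variance $R_e/3$. By \cite[Theorem~1.1]{BMM22},
\begin{equation}\label{conc}
\sup_j\bQ^0(\xi_e=j\mid\text{polygons of }e)\le C(1+R_e)^{-1/2}.
\end{equation}

\begin{lmm}\label{chain}
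Consider deterministic chains with $R_e/2\sigma\to\ell>0$, and integers $j_n$ with $j_n/a_n\to z$. Then $a_n$ times the probability that $\xi_e=j_n$ tends to $\varphi_\ell(z)$. Conditionally on this event, the rescaled height function converges to a Brownian bridge of length $\ell$ from $0$ to~$z$, and the largest oscillation of a polygon is $o(a_n)$ in probability.
\end{lmm}

\begin{proof}
After rescaling, a polygon has length $k_f/2\sigma$, and its increment has variance $k_f/(3a_n^2)=k_f/2\sigma$. Its oscillation has fourth moment at most $Ck_f^2$, and $\sum_{f\in e}k_f^2\le\Delta R_e=o(a_n^4)$. Without conditioning, the oscillations are thus negligible, and the invariance principle holds by Lyapunov's condition. For log-concave laws, the central limit theorem implies the uniform local limit theorem \cite[Lemma~2]{Ben73}. Under the conditioning, the law of the first two thirds of the chain has a density equal to a ratio of two local probabilities. This density is bounded, and converges to the corresponding Brownian density. The same holds for the last two thirds, and the result follows.
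\end{proof}

\subsection{Counting cores}

Let $E$ be the total number of slots, and set $\bar N=E-|F|=N+\|\bl\|$. We have $\bar N\sim N$. Consider a core with $j$ internal polygons, and leave the profiles aside. By the cycle lemma and the encoding of Section~\ref{secforest}, the number of ways to complete it is
\[
\varrho\,\frac{(E-1)!}{(\bar N+j)!}\prod_{f\notin\text{core}}2k_f .
\]
Up to a factor that depends neither on the core nor on~$g$, the core thus has weight $\varrho\,\bar N!/(\bar N+j)!$, divided by $2k_f$ for each of its internal polygons.

Fix the multigraph formed by the nodes and chains, with the colors of its nodes. There are finitely many possibilities. Let it have $s$ chains, $j_0$ nodes that are internal polygons, and $j_1$ unmarked white nodes, so that $s=g-1+\kappa+p+j_0+j_1$. We count the choices of core slots. Up to a constant that depends only on this multigraph, we obtain a factor $k_f-1$ for each polygon in a chain. A node of degree $d$ contributes $(k_f-1)\cdots(k_f-d+1)$ if it is an internal polygon, and $l(l-1)\cdots(l-d+1)$ if it is a hole.

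We now make the polygons independent, in the spirit of the Poisson embedding of~\cite{CP00}. If the chain $e$ contains $j_e$ polygons, Dirichlet's integral gives
\[
\frac{\bar N!}{(\bar N+j)!}=\frac{\bar N!}{N'!}\int_{x\in\mathbb R_+^s,\ \|x\|<1}(1-\|x\|)^{N'}\prod_e\frac{x_e^{j_e}}{j_e!}\,\dd x,\qquad N'=\bar N+j_0-s .
\]
The factors $1/j_e!$ cancel the orderings of the chains, and $\bar N!/N'!\sim\bar N^{g-1+\kappa+p}\,\bar N^{j_1}$. We discard the first power, and give weight $\bar N$ to each unmarked white node. The chains are now disjoint sets of polygons $F_e$, with weight
\begin{equation}\label{weights}
(1-\|x\|)^{N'}\prod_e\prod_{f\in F_e}(k_f-1)x_e\ \dd x .
\end{equation}

Finally, we normalize. We multiply each $\dd x_e$ by $\sigma$, and the weight of each node of degree $d$ by $\sigma^{1-d}$. Altogether this is a factor $\sigma^{1-g}$, whatever the multigraph. We also divide by $l^i$ for each hole, and divide $\varrho$ by~$\sigma$. For skeletons, as opposed to free skeletons, we multiply by $\sigma^{g/2}$ times the probability of closing.

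\subsection{Domination}

We drop the requirement that the polygons be distinct, and use $1-\|x\|\le\prod_e(1-x_e)$. This bounds the weights by a product measure, which we now describe. The \emph{size} $k_v$ of a node is its half-degree if it is a polygon, and $1$ if it is white.
\begin{itemize}
\item A mark or a hole of degree $d$ has weight $(k_v/\sigma)^{d-1}$.
\item The size of any other node of degree $d$ is distributed according to the measure $(k/\sigma)^{d-3}\,\sigma^{-2}k\,\mathsf m(\dd k)$, where $\mathsf m=\bar N\delta_1+\sum_f(k_f-1)\delta_{k_f}$. The measure $\sigma^{-2}k\,\mathsf m(\dd k)$ has bounded mass.
\item A chain has a parameter $x$ with measure $\sigma G(x)\dd x$ on $[0,1]$, where
\[
G(x)=(1-x)^{N-s}\prod_f\big(1+(k_f-1)x\big).
\]
Given~$x$, it contains each $f$ independently with probability $(k_f-1)x/(1+(k_f-1)x)$. We write $R(x)$ for its size.
\end{itemize}
We have $u-\log(1+u)\ge c\min(u,u^2)$ for $u\ge0$, and $\sum_f(k_f-1)^2\ge\sigma^2/2$. Therefore
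\[
G(x)\le C\exp\big(-c\,\sigma^2x\min(x,1/\Delta)\big)\le Ce^{-c\sigma x}.
\]
The variable $R(x)$ has mean at most $\sigma^2x$, and is a sum of independent terms bounded by $\Delta\le\sigma$. So $\varrho/\sigma$ has bounded moments of all orders under the product measure.

\paragraph{The closing probability.}
Fix a spanning tree of the multigraph. It meets every node, since $p\ge2$. Orient the $g$ other chains so that a node of degree $d$ is the origin of at most $\lfloor d/2\rfloor$ of them. This is possible by following Euler tours. Write $v(e)$ for the origin of~$e$. We claim that the probability of closing, given the polygons of the nodes and chains, is at most
\begin{equation}\label{closing}
C\prod_{e\text{ outside the tree}}\max(k_{v(e)},R_e)^{-1/2}.
\end{equation}
At each node, measure the levels of the core slots relative to one that belongs to the tree. For each $e$ outside the tree, \emph{choose} the variable $\xi_e$ if $R_e\ge k_{v(e)}$ or $v(e)$ is white. Otherwise, choose the level of the slot where $e$ starts. Closing prescribes all the chosen variables as functions of the other ones. A chosen $\xi_e$ costs the factor~\eqref{conc}. Suppose that $j$ slots are chosen at a node of size~$k$. In Lemma~\ref{polygon}(\textit{ii}), take the supremum over these $j$ coordinates and sum over the others. The result is at most $Ck^{-j/2}$, which proves~\eqref{closing}.

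\paragraph{Small sizes.}
For $R\ge1$, set $S(R)=\sum_f(k_f-1)\min(k_f,R)$, and note that $S(R)\ge N$. Markov's inequality applied to $e^{-R(x)/R}$ bounds the probability that $R(x)\le R$ by
\[
C\exp\big(-c\min(x,1/\sigma)\,S(R)/R\big).
\]
Its integral against $G(x)\dd x$ is at most $CR/S(R)$. On the other hand,
\[
\int_{k\le R}k\,\mathsf m(\dd k)\le\bar N+S(R)\le CS(R).
\]
For a node $v$ of degree~$3$ that is neither a mark nor a hole, and a chain~$e$, the measure of $\{\max(k_v,R_e)\le R\}$ is thus at most $CR/\sigma$. Consequently,
\begin{equation}\label{ui}
\big(\sigma/\max(k_v,R_e)\big)^{1/2}\quad\text{is bounded in }L^{3/2}.
\end{equation}

\paragraph{Conclusion.}
In a dominant core, a leaf is the origin of no chain outside the tree, a cubic node is the origin of at most one, and large holes have size of order~$\sigma$. By \eqref{closing}, \eqref{ui}, independence and H\"older's inequality, the product of $\varrho/\sigma$ and of the normalized closing probability is bounded in $L^{4/3}$. It is thus uniformly integrable.

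The other cores are negligible. A node of degree $d\ge4$ that is neither a mark nor a hole is the origin of at most $d-2$ chains. We bound the factors of all but one of them by $(\sigma/k_v)^{1/2}$. We are left with the cubic case, multiplied by $(k_v/\sigma)^{(d-3)/2}=o(1)$. Likewise, a mark or a small hole of degree $d\ge2$ is the origin of at most $d-1$ chains, which leaves a factor $(k_v/\sigma)^{(d-1)/2}=o(1)$.

Without the closing factor, the same bounds show that the total normalized weight of free skeletons is bounded.

\subsection{Asymptotics of dominant cores}

We first replace the random selection with independent fair choices at all slots. The core is then still a ribbon graph. Fix a dominant ribbon structure, rooted by an orientation at the first mark. We do not assume that it has one face. It has no automorphism, so we may fix local orientations at its nodes and transport them along its chains.

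To realize this structure, we choose an orientation and the core slots of each polygon, with the prescribed cyclic order at the nodes. The arrangement at the white vertices is then forced. A polygon in a chain has weight exactly $k_f-1$. Whatever the selected sides, half of the ordered triples of slots have the prescribed cyclic order. So a cubic node has total weight
\[
\bar N+\sum_f\frac{(k_f-1)(k_f-2)}2=\frac{\sigma^2}2+\|\bl\|\sim\frac{\sigma^2}2 .
\]
A hole of degree $d$ has weight $2l(l-1)\cdots(l-d+1)/(d-1)!$. For a large hole, after normalization, this tends to $2L^{d-1}/(d-1)!$. This is twice the volume of the simplex of the lengths of its $d$ boundary edges.

In a large hole, an arc with $m$ sides contains $m/2$ selected sides, up to an error bounded by twice the oscillation of the polygon. The points where the chains are attached are thus asymptotically uniform and independent of the profile. The rescaled profile converges to a Brownian bridge with variance $2\sigma/a_n^2=3$ per unit length. The polygons at the other nodes have oscillation $o(a_n)$ in probability.

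Set $x_e=2\ell_e/\sigma$ and $y=2\sum_e\ell_e$. By uniform integrability, we may restrict the $\ell_e$ to a compact subset of $(0,\infty)$, and discard configurations of vanishing weight. The total weight~\eqref{weights} of the chains has density
\[
(1-\|x\|)^{N'}\prod_f\big(1+(k_f-1)\|x\|\big)\longrightarrow\exp\big(-\|\bL\|y-y^2/2\big),
\]
where the omission of the polygons at the nodes does not affect the limit. This is proportional to $\varphi_1(w)$, with $w=y+\|\bL\|$.

Given~$x$, each $f$ lies in $F_e$ with probability $(k_f-1)x_e/(1+(k_f-1)\|x\|)$, independently over~$f$. So $R_e$ has mean asymptotic to $2\sigma\ell_e$ and variance $O(\Delta\sigma)=o(\sigma^2)$. Hence $R_e/2\sigma\to\ell_e$ and $\varrho/\sigma\to w$ in probability.

We apply Lemma~\ref{chain} to the $g$ chains outside a spanning tree, whose increments are prescribed by closing. We apply the unconditioned invariance principle to the other chains. The change of variables produces a factor $2$ for each chain, and each cubic node produces a factor~$1/2$. The difference between the number of chains and the number of cubic nodes is fixed. The limiting weight is therefore~\eqref{param}, with Brownian bridges along the edges, times a positive constant that does not depend on the ribbon structure.

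It remains to return to the random selection. The ribbon structure of the core, and the points of attachment on the large holes, depend only on the choices at two kinds of slots. The first are the core slots of the large holes. The second are the core slots of a cubic node that contain another core slot of the same node. If a cubic node has two such slots, then they are nested, so their levels differ. Moreover, the vertices of the limiting scheme have distinct heights almost surely. With probability tending to~$1$, the skeleton is thus such that all these slots have distinct levels. By Proposition~\ref{bij}, their choices are then independent and fair, as we assumed.

The normalized weight of the skeletons therefore converges to a finite limit, and the part that corresponds to $\cE$ has a positive limit. This proves~(\textit i). Since free skeletons have bounded normalized weight, it also proves~(\textit{ii}). The factors that we removed depend on $g$ only through $\bar N^g\sigma^g\sigma^{-g/2}$, which gives~(\textit{iii}).\qed

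\end{document}
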